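\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\He}{\mathbb H}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}}

\begin{document}

\title{Dahlberg's theorem in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a sub-Laplacian on a Carnot group $\G$. If the first Heisenberg group is not a quotient of $\G$, we prove that $L$-harmonic measure is an $A_\infty$ weight with respect to the perimeter measure in every chord-arc domain, and in particular in every intrinsic Lipschitz domain. In all the other Carnot groups we construct an intrinsic Lipschitz domain for which the two measures are mutually singular.
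\end{abstract}

\maketitle

\section{Introduction}

A theorem of Dahlberg \cite{Da} states that in a bounded Lipschitz domain of $\R^n$ the harmonic measure $\omega^x$ and the surface measure $\sigma$ satisfy the \emph{$A_\infty$ estimate}
\begin{equation}\label{ainf}
 C^{-1}\Big(\frac{\sigma(E)}{\sigma(\Delta)}\Big)^{1/\alpha}
 \le \frac{\omega^x(E)}{\omega^x(\Delta)}
 \le C\Big(\frac{\sigma(E)}{\sigma(\Delta)}\Big)^{\alpha}.
\end{equation}
Here $\Delta$ is any surface ball far from the pole $x$, $E\subset\Delta$ is any Borel set, and $C,\alpha>0$ depend on the domain. David and Jerison \cite{DJ} and Semmes \cite{Se} extended \eqref{ainf} to chord-arc domains.

We determine the Carnot groups in which these theorems hold for the sub-Laplacian. Let $\G$ be a Carnot group with Lie algebra $V_1\oplus V_2\oplus\cdots$ and homogeneous dimension $Q\ge3$. Fix a scalar product on $V_1$ and an orthonormal basis $X_1,\dots,X_m$, and let
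\[
 L=X_1^2+\dots+X_m^2,\qquad \nabla f=(X_1f,\dots,X_mf).
\]
Balls $B(x,r)$ refer to the Carnot--Carath\'eodory distance $d$. We write $\He^n$ for the Heisenberg group of dimension $2n+1$. We say that \emph{$\He^1$ is a quotient of $\G$} if there is a surjective homomorphism $\G\to\He^1$ commuting with dilations.

The harmonic measure $\omega^x$ of an open set $\Omega\subset\G$ is the exit law of the diffusion generated by $L$ and started at $x$. If $\Omega$ has locally finite perimeter, we write $\nabla\one_\Omega=\nu\sigma$, where $\sigma$ is the perimeter measure and $|\nu|=1$. Let
\[
 \rho(x)=d(x,\p\Omega),\qquad R_0=\operatorname{diam}\p\Omega,\qquad
 \Delta(\xi,r)=B(\xi,r)\cap\p\Omega .
\]
A connected open set $\Omega$, either bounded or with unbounded boundary, is a \emph{chord-arc domain} if the following hold for some $M$, all $\xi\in\p\Omega$ and all $0<r<R_0$:
\begin{itemize}
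\item[(C1)] both $B(\xi,r)\cap\Omega$ and $B(\xi,r)\setminus\overline\Omega$ contain a ball of radius $r/M$;
\item[(C2)] any $x,y\in\Omega$ are joined by a chain of at most $M\log\big(2+\frac{d(x,y)}{\min\{\rho(x),\rho(y)\}}\big)$ balls of the form $B(z,\rho(z)/4)$ with $z\in\Omega$;
\item[(C3)] $M^{-1}r^{Q-1}\le\sigma(\Delta(\xi,r))\le Mr^{Q-1}$.
\end{itemize}
An open set $\Omega\neq\emptyset,\G$ is an \emph{intrinsic Lipschitz domain} if there are a unit vector $X\in V_1$ and $c>0$ such that
\begin{equation}\label{cone}
 B(x\exp(tX),ct)\subset\Omega\qquad\text{for all }x\in\overline\Omega\text{ and }t>0 .
\end{equation}
These are the supergraphs of entire intrinsic Lipschitz functions, see \cite{FS}. They are chord-arc domains (Lemma \ref{lip}).

\begin{theorem}\label{main}
Assume that $\He^1$ is not a quotient of $\G$, and let $\Omega\subset\G$ be a chord-arc domain. There are $A,C,\alpha>0$, depending only on $\G$, $L$ and $M$, such that \eqref{ainf} holds for all $\Delta=\Delta(\xi,r)$ with $\xi\in\p\Omega$ and $r<R_0/A$, all $x\in\Omega\setminus B(\xi,Ar)$, and all Borel sets $E\subset\Delta$.
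\end{theorem}

\begin{theorem}\label{sing}
Assume that $\He^1$ is a quotient of $\G$. There is an intrinsic Lipschitz domain $\Omega\subset\G$ such that $\omega^x$ and $\sigma$ are mutually singular for every $x\in\Omega$. If $\G=\He^1$, then $\p\Omega$ can be taken to be the graph of an intrinsic $C^1$ function which is uniformly as small as we wish, together with its intrinsic gradient.
\end{theorem}

So the $A_\infty$ form of Dahlberg's theorem holds in $\He^n$ exactly when $n\ge2$. Theorem \ref{main} also covers every group of Heisenberg type other than $\He^1$, and complexified Carnot groups of any step. Theorem \ref{sing} covers the nonabelian free groups and the filiform groups.

Potential theory in domains satisfying (C1) and (C2) was developed by Capogna and Garofalo \cite{CG1}. To our knowledge, \eqref{ainf} was available for sub-Laplacians in two classes of domains. The first consists of Euclidean smooth domains with a uniform outer ball condition, see Lanconelli and Uguzzoni \cite{LU} and Capogna, Garofalo and Nhieu \cite{CGN1,CGN2}. The second consists of the flag domains of $\He^1$, which are invariant under the center. There Orponen and Villa \cite{OV} solve the $L^2$ Dirichlet and Neumann problems. We know of no nonabelian group in which the case of general intrinsic Lipschitz domains had been decided.

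The difference between $\He^1$ and the higher Heisenberg groups in quantitative rectifiability was discovered by Naor and Young \cite{NY1,NY2}. Chousionis, Li and Young proved a square Carleson estimate for the flatness of intrinsic Lipschitz graphs in $\He^n$, $n\ge2$, in \cite{CLY1}. They showed in \cite{CLY2} that in $\He^1$ this estimate fails and the Riesz transform can be unbounded. Our example superposes corrugations in the manner of \cite{NY2,CLY2}. It is an analogue of the singular caloric measure of Kaufman and Wu \cite{KW}.

The Euclidean proofs meet three obstacles:
\begin{itemize}
\item[--] the field $X$ in \eqref{cone} does not commute with $L$, so the Rellich identity acquires an interior term with no sign;
\item[--] the map $w\exp(tX)\mapsto w\exp((t-\varphi(w))X)$ that flattens the graph of $\varphi$ need not be Lipschitz for $d$;
\item[--] a smooth boundary need not be an intrinsic graph near a characteristic point.
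\end{itemize}

Our starting point is the method used by Gerosa, Monti and Morbidelli \cite{GMM} for a trace theorem at characteristic points. They join two points by a chain of horizontal flows, including approximate commutators, chosen according to the position of the boundary. They then integrate the gradient along the chain and sum over the scales with the inequalities of Minkowski and Hardy. We apply this scheme to the function $\one_\Omega$, with chains orthogonal to the average normal. Such chains fill a vertical hyperplane, for every normal, exactly when $\He^1$ is not a quotient (Section \ref{struct}). The outcome is a Carleson estimate for the flatness of $\Omega$, in a weak norm modelled on the $\alpha$-numbers of Tolsa \cite{To} (Section \ref{carl}).

The passage to harmonic functions is an integration by parts against a regularized distance, in the tradition of \cite{KP,DEM,Fe}. A commutator term appears, and the hypothesis on $\G$ is used again to remove it. The last step, from square function estimates to \eqref{ainf}, follows \cite{KKPT,GMT}.

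\medskip\noindent\textbf{Notation.}
We identify $\G$ with its Lie algebra through the exponential map. Dilations are denoted by $\delta_r$ and Lebesgue measure by $|\cdot|$. For $e\in V_1$, $\langle x,e\rangle$ is the product of $e$ with the first layer component of $x$. A \emph{vertical half-space} is a set $\{\langle x,e\rangle>c\}$ with $|e|=1$. We put $\dv V=\sum_iX_iV_i$. In Sections \ref{struct}--\ref{good}, constants $c,C$ depend only on $\G$, $L$ and $M$, unless a subscript shows otherwise. When $R_0<\infty$ we also use (C1) and (C3) for $r$ up to a fixed multiple of $R_0$, which only changes $M$.

\section{Structure of vertical hyperplanes}\label{struct}

In this section and in the next one, $\He^1$ is not a quotient of $\G$. For a unit vector $e\in V_1$, let $e^\perp$ be its orthogonal complement in $V_1$. The hyperplane $W_e=\{\langle x,e\rangle=0\}$ is a normal subgroup. Every point can be written uniquely as $x=\exp(se)w$ with $s=\langle x,e\rangle$ and $w\in W_e$, and $dx=ds\,dw$.

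\begin{lemma}\label{alg}
We have $[e^\perp,e^\perp]=V_2$, and $e^\perp$ generates the Lie algebra of $W_e$.
\end{lemma}

\begin{proof}
Suppose that a nonzero $\lambda\in V_2^*$ vanishes on $[e^\perp,e^\perp]$. The skew form $\lambda([\cdot,\cdot])$ on $V_1$ is nonzero and vanishes on a hyperplane, so it has rank two. If $N$ is its kernel, then $N\oplus\ker\lambda\oplus V_3\oplus\cdots$ is a graded ideal with quotient the Lie algebra of $\He^1$. This is excluded.

Let $\mathfrak h$ be the algebra generated by $e^\perp$. The derivation $\operatorname{ad}_e$ maps $e^\perp$ into $V_2\subset\mathfrak h$, and hence preserves $\mathfrak h$. Thus $\R e+\mathfrak h$ is a subalgebra containing $V_1$, and $\mathfrak h$ has codimension one.
\end{proof}

\begin{lemma}\label{curves}
There is $C_0$ such that, for every unit $e\in V_1$, each $h\in\G$ with $\langle h,e\rangle\ge0$ is joined to $0$ by a piecewise smooth horizontal curve $\gamma$, starting at $0$, with length at most $C_0d(0,h)$ and with $\langle\dot\gamma,e\rangle\ge0$. If $h\in W_e$, then $\langle\dot\gamma,e\rangle=0$.
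\end{lemma}

\begin{proof}
After following $e$ for the time $\langle h,e\rangle$, we may assume $h\in W_e$. Fix $e_0$, and let $T_1(e),\dots,T_{m-1}(e)$ be a basis of $e^\perp$ depending smoothly on $e$ near $e_0$. By Lemma \ref{alg} and the proof of Chow's theorem, some map
\[
 (t_1,\dots,t_k)\mapsto\exp(t_1T_{i_1}(e))\cdots\exp(t_kT_{i_k}(e))\in W_e
\]
is a submersion at some point $t^0$ when $e=e_0$. Appending the inverse word, we may assume that its value there is $0$. By the implicit function theorem with parameter $e$, the image of $\{|t-t^0|\le1\}$ contains $W_e\cap B(0,c)$ for some $c>0$ and all $e$ near $e_0$. We conclude by compactness of the unit sphere and by dilation.
\end{proof}

\begin{lemma}\label{matrix}
For each $Z\in V_2$ there is a smooth map $p\mapsto(c_{kl}(p))$ from $\R^m$ to the skew matrices such that
\[
 Z=\sum_{k,l}c_{kl}(p)X_kX_l\ \text{ for all }p,\qquad
 \sum_kp_kc_{kl}(p)=0\ \text{ for }|p|\ge1/2 .
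\]
\end{lemma}

\begin{proof}
For $p\ne0$ these two linear conditions have a skew solution, by Lemma \ref{alg}. The solution of least norm is smooth in $p\neq0$. Inside $\{|p|<1/2\}$ we interpolate, with a cutoff function, between it and a constant solution of the first condition.
\end{proof}

\section{Carleson's property}\label{carl}

Here $\Omega$ satisfies (C1) and (C3). Let $\T(\xi,r)$ be the set of functions $x\mapsto\zeta(\delta_{1/r}(\xi^{-1}x))$ with $\zeta\in C^1_c(B(0,1))$ and Euclidean norm $\|\zeta\|_{C^1}\le1$. For two sets $F,F'$ put
\[
 d_{\xi,r}(F,F')=r^{-Q}\sup_{\zeta\in\T(\xi,r)}\Big|\int(\one_F-\one_{F'})\zeta\,dx\Big| .
\]
For $\xi\in\p\Omega$, we measure the oscillation of the normal and the flatness of $\Omega$ by
\[
 a(\xi,r)=\min_{p\in V_1}\ \sup_{\zeta\in\T(\xi,r)}r^{1-Q}\Big|\int\zeta\,(\nu-p)\,d\sigma\Big|,
 \qquad b(\xi,r)=\inf_Hd_{\xi,r}(\Omega,H),
\]
where $H$ runs over the vertical half-spaces. Note that $b\le C$.

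\begin{theorem}\label{flat}
For $\xi_0\in\p\Omega$ and $0<R\le CR_0$ we have
\[
 \int_0^R\int_{\Delta(\xi_0,R)}b(\xi,r)^2\,d\sigma(\xi)\frac{dr}r\le CR^{Q-1}.
\]
\end{theorem}

We use the dyadic cubes of \cite{HK} on the metric space $\p\Omega$. A cube $P$ of side $\ell(P)$ lies between two concentric surface balls with radii comparable to $\ell(P)$. There are finitely many dyadic systems such that each surface ball is contained in a cube of comparable size from one of them.

\begin{lemma}\label{acarl}
The estimate of Theorem \ref{flat} holds with $a$ in place of $b$.
\end{lemma}

\begin{proof}
Let $\nu_P$ be the $\sigma$-average of $\nu$ on $P$, and let $d_P=\sum(\nu_{P'}-\nu_P)\one_{P'}$, the sum being over the children of $P$. Suppose $\Delta(\xi,r)\subset P$ with $\ell(P)\simeq r$. Each $\zeta\in\T(\xi,r)$ is $C/r$-Lipschitz and each $d_{P'}$ has mean zero. Therefore
\[
 \Big|\int\zeta\,(\nu-\nu_P)\,d\sigma\Big|
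 \le C\sum_{P'\subset P}\frac{\ell(P')}{\ell(P)}\,\sigma(P')^{1/2}\|d_{P'}\|_{L^2(\sigma)} .
\]
The Cauchy--Schwarz inequality gives
\[
 a(\xi,r)^2\sigma(P)\le C\sum_{P'\subset P}\frac{\ell(P')}{\ell(P)}\|d_{P'}\|^2_{L^2(\sigma)} .
\]
The pairs $(\xi,r)$ associated with $P$ have $d\sigma\,dr/r$-measure at most $C\sigma(P)$. Summing over the cubes of side at most $CR$ in $\Delta(\xi_0,CR)$, we obtain the bound $C\sum\|d_{P'}\|^2_{L^2(\sigma)}$. By orthogonality within each system, this is at most $CR^{Q-1}$.
\end{proof}

\begin{proposition}\label{rec}
There are $\e\in(0,1)$ and $\Lambda>1$ such that
\begin{equation}\label{recur}
 b(\xi,r)\le\tfrac12\,b(\xi,\e r)+C\,a(\xi,\Lambda r)
\end{equation}
for all $\xi\in\p\Omega$ and $0<r\le CR_0$.
\end{proposition}

\begin{proof}
We may assume $\xi=0$ and $r=1$. Let $\Lambda=3+3C_0$ and $a=a(0,\Lambda)$. Let $p=|p|e$, with $|e|=1$, realize the minimum defining $a$, and put $s(x)=\langle x,e\rangle$. The number $\e$ is fixed at the end.

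\step{Step 1. Integration along the curves.}
Let $h\in B(0,3)$ with $s(h)\ge0$, and let $\gamma:[0,1]\to\G$ be given by Lemma \ref{curves}. For $\phi\in C^1_c(B(0,1))$, the right invariance of Lebesgue measure yields
\[
 I(h,\phi):=\int\big(\one_\Omega(xh)-\one_\Omega(x)\big)\phi(x)\,dx
 =\int_0^1\!\!\int\phi(y\gamma(t)^{-1})\langle\nu(y),\dot\gamma(t)\rangle\,d\sigma(y)\,dt .
\]
The functions $y\mapsto\phi(y\gamma(t)^{-1})$ are supported in $B(0,\Lambda)$ and have $C^1$ norm at most $C\|\phi\|_{C^1}$. Writing $\nu=(\nu-p)+p$, we find
\begin{align}
 I(h,\phi)&\ge-Ca\|\phi\|_{C^1}&&\text{if }\phi\ge0,\label{up}\\
 |I(h,\phi)|&\le Ca\|\phi\|_{C^1}&&\text{if }h\in W_e.\label{tang}
\end{align}

\step{Step 2. The boundary lies in a strip.}
We claim that for each $\tau\in(0,1)$ there is $a_\tau>0$ such that, if $a<a_\tau$, then
\begin{equation}\label{strip}
 \one_\Omega=\one_{\{s>0\}}\qquad\text{in }B(0,1)\cap\{|s|\ge\tau\}.
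\end{equation}
Suppose $y\in B(0,1)\setminus\Omega$ and $s(y)\ge\tau$. By (C1) there are balls
\[
 B(x',c\tau)\subset B(0,\tau/4)\cap\Omega,\qquad B(y',c\tau)\subset B(y,\tau/4)\setminus\Omega .
\]
The point $h=x'^{-1}y'$ lies in $B(0,3)$ and $s(h)>0$. By uniform continuity of the product, $B(x',c_\tau)h\subset B(y',c\tau)$ for some $0<c_\tau\le c\tau$. If $\phi\geq0$ is a bump function on $B(x',c_\tau)$, then $I(h,\phi)=-\int\phi$. So \eqref{up} bounds $a$ from below in terms of $\tau$. A point $y\in\Omega$ with $s(y)\le-\tau$ is treated in the same way, with the roles of $0$ and $y$ exchanged.

We take $\tau=\kappa\e$, where $\kappa\le1/8$ is a small constant depending only on the group. If $a\ge a_\tau$, then \eqref{recur} holds because $b\le C$. We therefore assume \eqref{strip}.

\step{Step 3. Choice of the half-space.}
By \eqref{strip}, $d_{0,\e}(\Omega,\{s>0\})\le C\kappa$. Let $H'=\{\langle x,e'\rangle>c'\}$ be any vertical half-space with
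\[
 \beta:=d_{0,\e}(\Omega,H')\le b(0,\e)+\kappa .
\]
Then $d_{0,\e}(H',\{s>0\})\le C\kappa$. By dilation and compactness, for $\kappa$ small this forces $|e'-e|\le1/2$ and $|c'|\le\e/8$.

Let $\phi\ge0$ be the dilate of a fixed smooth function, supported in $B(0,\e)$ and equal to $1$ on $B(0,\e/2)$. For a unit vector $T\in e^\perp$ we have
\[
 c\,\e^{Q-1}|\langle e',T\rangle|\le\Big|\int_{H'}T\phi\Big|
 \le\Big|\int_\Omega T\phi\Big|+C\e^{Q-1}\beta\le C_\e a+C\e^{Q-1}\beta ,
\]
because $\int_\Omega T\phi=-\int\phi\langle\nu-p,T\rangle d\sigma$. Hence $|e'-e|\le C\beta+C_\e a$. The half-space $H=\{s>c'\}$ differs from $H'$, inside $B(0,\e)$, by a set of measure at most $C\e^Q|e'-e|$. Thus
\begin{equation}\label{small}
 d_{0,\e}(\Omega,H)\le C\beta+C_\e a .
\end{equation}

\step{Step 4. Transport of the test function.}
Let $\zeta\in\T(0,1)$. Let $\zeta_0$ be its product with a cutoff function of $s/\e$, equal to $1$ for $|s|\le\e/8$ and to $0$ for $|s|\ge\e/4$. By \eqref{strip}, $\zeta$ and $\zeta_0$ have the same integral against $\one_\Omega-\one_H$.

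Fix $\chi_1\in C_c^\infty(B(0,1/2))$ with $\chi_1\ge0$ and $\chi_1(0)>0$. Let $\chi$ be the restriction of $\chi_1\circ\delta_{1/\e}$ to $W_e$, normalized by $\int\chi\,dw=1$. For $x=\exp(se)w$ and $h\in W_e$ put
\[
 \phi_h(x)=\chi(w)\zeta_0(xh),\qquad
 \zeta_1(x)=\int_{W_e}\phi_h(x)\,dh=\chi(w)\int_{W_e}\zeta_0(\exp(se)h)\,dh .
\]
The function $\phi_h$ is supported in $B(0,\e)$, vanishes unless $h\in B(0,2)$, and has $C^1$ norm at most $C_\e$. Moreover $C^{-1}\e^{Q-1}\zeta_1\in\T(0,\e)$. Fubini's theorem gives
\[
 \int_\Omega(\zeta_0-\zeta_1)\,dx=\int_{W_e}I(h,\phi_h)\,dh,\qquad\int_H(\zeta_0-\zeta_1)\,dx=0 .
\]
From \eqref{tang} and \eqref{small} we deduce
\[
 \Big|\int(\one_\Omega-\one_H)\zeta\Big|\le C_\e a+\Big|\int(\one_\Omega-\one_H)\zeta_1\Big|
 \le C_\e a+C\e\,d_{0,\e}(\Omega,H)\le C_\e a+C_1\e\beta ,
\]
with $C_1\geq1$ independent of $\e$. We choose $\e=1/(2C_1)$ and take the infimum over $H'$.
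\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
Since $b$ is bounded, iteration of \eqref{recur} gives
\[
 b(\xi,r)\le C\sum_{k\ge0}2^{-k}a(\xi,\Lambda\e^kr).
\]
The right-hand side is a discrete Hardy operator in $r$. We conclude by Minkowski's inequality, the dilation invariance of $dr/r$, and Lemma \ref{acarl}.
\end{proof}

\section{Scheme of the proof}

We reduce Theorems \ref{main} and \ref{sing} to two propositions, one for each case.

\begin{proposition}\label{cme}
Assume that $\He^1$ is not a quotient of $\G$ and that $\Omega$ is a chord-arc domain. If $Lu_i=0$ in $\Omega$ and $\sum_{i=1}^ku_i^2\le1$, then
\[
 \sum_{i=1}^k\int_{\Omega\cap B(\xi,R)}|\nabla u_i|^2\rho\,dx\le CR^{Q-1}
\]
for all $\xi\in\p\Omega$ and $R<R_0$, with $C$ independent of $k$.
\end{proposition}

For the second proposition, we realize $\He^1$ as $\R^3$ with the vector fields
\[
 X=\p_x,\qquad Y=\p_y+x\,\p_z .
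\]
For a continuous $\varphi:\R^2\to\R$ with $\|\varphi\|_\infty<1$, let $\Omega_\varphi=\{x>\varphi(y,z)\}$. Let $\mu_\varphi$ be the projection on the $(y,z)$-plane of its harmonic measure with pole $o=(2,0,0)$. This is a probability measure, since the $x$-coordinate of the diffusion is a Brownian motion. The intrinsic gradient of a smooth $\varphi$ is $\B\varphi=\varphi_y+\varphi\varphi_z$. Let
\[
 \mathcal F=\{\varphi\in C_c^\infty(\R^2):\|\varphi\|_\infty<1,\ \|\B\varphi\|_\infty<1\}.
\]
For $\varphi\in\mathcal F$ and continuous $\varphi_j$ we have
\begin{equation}\label{weak}
 \|\varphi_j-\varphi\|_\infty\to0\quad\Longrightarrow\quad\mu_{\varphi_j}\to\mu_\varphi\text{ weakly}.
\end{equation}
Indeed, along the diffusion, $x-\varphi$ is a semimartingale with locally bounded drift and with quadratic variation growing at rate at least $2$. So it takes negative values immediately after its first zero, and the exit times converge almost surely.

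\begin{proposition}\label{pert}
Let $\varphi\in\mathcal F$, let $K\subset\R^2$ be a closed square and let $\e>0$. There are $\varphi'\in\mathcal F$ and a compact set $F\subset K$ with
\[
 \|\varphi'-\varphi\|_\infty<\e,\quad\|\B\varphi'-\B\varphi\|_\infty<\e,\quad
 |K\setminus F|<\e,\quad\mu_{\varphi'}(F)<\e .
\]
\end{proposition}

The propositions are proved in Sections \ref{good} and \ref{bad}. We also need the following known facts.

\begin{lemma}\label{lip}
In any Carnot group, an intrinsic Lipschitz domain is a chord-arc domain. Its perimeter measure is comparable to the image of Lebesgue measure on $W_X$ under the graph map $w\mapsto w\exp(\varphi(w)X)$.
\end{lemma}

\begin{proof}
The cone in \eqref{cone} and its inverse give (C1). For $t\ge Cd(x,y)$, dilation and continuity give $d(x\exp(tX),y\exp(tX))\le ct/8$. Following $X$ from $x$ and from $y$, we obtain (C2).

By \eqref{cone}, $(X+T)\one_\Omega\ge0$ for all small $T\in V_1$. So $\Omega$ has locally finite perimeter and $\sigma\simeq X\one_\Omega$, which is the stated image measure. Testing $X\one_\Omega$ with a bump function gives the upper bound in (C3). The lower bound follows from (C1) and the relative isoperimetric inequality \cite{GN}.
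\end{proof}

In a chord-arc domain, let $x_{\xi,r}$ be the center of the interior ball in (C1). There is $A_0$ such that, for $r<R_0/A_0$, $x\in\Omega\setminus B(\xi,A_0r)$ and Borel sets $E\subset\Delta(\xi,r)$,
\begin{equation}\label{nta}
 0<\omega^x(\Delta(\xi,2r))\le C\omega^x(\Delta(\xi,r)),\qquad
 \omega^{x_{\xi,r}}(E)\simeq\frac{\omega^x(E)}{\omega^x(\Delta(\xi,r))}.
\end{equation}
These are the doubling property and the change of pole formula. As in \cite{JK}, they follow from the scale invariant boundary Harnack principle and the Green function estimate $\omega^x(\Delta(\xi,r))\simeq r^{Q-2}G_\Omega(x,x_{\xi,r})$. See \cite{CG1} for bounded domains, and \cite{LS,KM} for a setting that includes unbounded ones.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\omega=\omega^x$ and fix one dyadic system. Let $P_0$ be a cube of side at most $r$ contained in $\Delta(\xi,Cr)$. If $A$ is large, \eqref{nta} applies at all the scales used below.

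\step{Step 1.}
Suppose that some cubes $P\subset P_0$ contain pairwise disjoint Borel sets $E_P$ with $\omega(E_P)\ge\omega(P)/2$. We claim that
\begin{equation}\label{pack}
 \sum_P\sigma(P)\le C\sigma(P_0).
\end{equation}
Let $u_P(y)=\omega^y(E_P)$, and let $\xi_P$ be the center of $P$ and $\ell=\ell(P)$. By \eqref{nta}, $u_P\ge c$ at $x_{\xi_P,C\ell}$. The fundamental solution of $L$ is comparable to $d^{2-Q}$ \cite{Fo}, and comparison with it gives $u_P(y)\le C(\ell/d(y,\xi_P))^{Q-2}$. Hence $u_P\le c/2$ at $x_{\xi_P,C'\ell}$ for $C'$ large.

By (C2), these two points are joined by a bounded number of balls $B(z,\rho(z)/4)$ with $\rho(z)\simeq\ell$. In one of them $\sup|\nabla u_P|\ge c/\ell$. Interior estimates and the Poincar\'e inequality on $B(z,\rho(z)/2)$ give
\[
 \int_{\Omega\cap B(\xi_P,C\ell)}|\nabla u_P|^2\rho\,dx\ge c\,\ell^{Q-1}\ge c\,\sigma(P).
\]
Since $\sum u_P^2\le\sum u_P\le1$, Proposition \ref{cme}, applied to finite subfamilies, proves \eqref{pack}.

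\step{Step 2.}
By doubling, there is $\tau\in(0,1/2]$ such that each subcube of $P_0$ has at least $2\tau$ times the $\omega$-measure of its parent. Let $E\subset P_0$ satisfy $\omega(E)<\tau^k\omega(P_0)$. Enlarging $E$, we may assume it is relatively open in $P_0$.

For $1\le j\le k$, let $\mathcal P_j$ be the family of maximal cubes $P\subset P_0$ with $\omega(E\cap P)>\tau^j\omega(P)$. Let $O_j$ be their union and $O_0=\emptyset$. Then $E\subset O_1\subset\dots\subset O_k$. By maximality, $\omega(E\cap P)\le\frac12\tau^{j-1}\omega(P)$ for $P\in\mathcal P_j$, and so
\begin{equation}\label{cz}
 \omega(O_i\cap P)\le\tfrac12\tau^{j-1-i}\omega(P),\qquad P\in\mathcal P_j,\quad i<j .
\end{equation}
Thus Step 1 applies to the sets $E_P=P\setminus O_{j-1}$, and gives $k\sigma(E)\le C\sigma(P_0)$. Consequently there is a fixed $k_0$ such that, for every cube $P\subset P_0$ and every Borel set $E\subset P$,
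\begin{equation}\label{comp}
 \omega(E)<\tau^{k_0}\omega(P)\quad\Longrightarrow\quad\sigma(E)\le\sigma(P)/2 .
\end{equation}

\step{Step 3.}
We finish as in \cite{CF}. By \eqref{cz} and \eqref{comp}, $\sigma(O_i)\le\frac12\sigma(O_{i+k_0+1})$ whenever $i+k_0+1\le k$. Iterating, we get
\[
 \sigma(E)/\sigma(P_0)\le C\big(\omega(E)/\omega(P_0)\big)^\alpha .
\]
Passing to complements in \eqref{comp}, we see that $\sigma(E)<\sigma(P)/2$ implies $\omega(E)\le(1-\tau^{k_0})\omega(P)$. The same stopping cubes and iteration, with the two measures exchanged, give the opposite power estimate. Finally, $\Delta(\xi,r)$ is covered by a bounded number of cubes $P_0$ whose measures $\omega$ and $\sigma$ are comparable to its own. This proves \eqref{ainf}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sing}]
Let first $\G=\He^1$. Starting from $\varphi_0=0$, apply Proposition \ref{pert} with $K_k=[-k,k]^2$ and $\e_k\le2^{-k}$, obtaining $\varphi_k$ and $F_k$. By \eqref{weak}, the inequality $\mu_\psi(F_k)<2^{-k}$ holds for all continuous $\psi$ in a uniform neighborhood of $\varphi_k$. We choose the later $\e_j$ so small that $\varphi=\lim\varphi_k$ lies in all these neighborhoods. By the Borel--Cantelli lemma, $\limsup F_k$ has full Lebesgue measure and is $\mu_\varphi$-null.

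A curve with velocity $X+\beta(t)Y$ and $|\beta|\le1$ cannot leave $\overline\Omega_{\varphi_k}$. Indeed, at boundary points the derivative of $x-\varphi_k$ along it is $1-\beta\,\B\varphi_k>0$. This invariance passes to $\overline\Omega_\varphi$. Starting from $0$, these curves reach the points $(T,\int_0^T\beta\,dt,\int_0^Tt\beta\,dt)$, which fill a neighborhood of $\exp X$. By dilation, $\Omega_\varphi$ satisfies \eqref{cone}.

Lemma \ref{lip} now shows that $\omega^o$ and $\sigma$ are mutually singular. By Harnack's inequality the same holds for every pole. The functions $\B\varphi_k$ converge uniformly, so the graph of $\varphi$ is intrinsic $C^1$ by the approximation criterion of \cite{ASV}. Both $\varphi$ and its intrinsic gradient are bounded by $\sum\e_k$, which is as small as we wish.

Now let $\pi:\G\to\He^1$ be a quotient map. After a rotation of the basis of $V_1$ and an automorphism of $\He^1$, we have $\pi_*X_1=X$, $\pi_*X_2=Y$ and $\pi_*X_i=0$ for $i\geq3$. Then $\Omega=\pi^{-1}(\Omega_\varphi)$ satisfies \eqref{cone} with axis $X_1$. The map $\pi$ sends the diffusion of $\G$ to that of $\He^1$, and hence harmonic measure to harmonic measure. It also restricts to a homomorphism of $W_{X_1}$ onto $\{x=0\}$, under which null sets have null preimages. We conclude by Lemma \ref{lip}.
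\end{proof}

\section{Case without Heisenberg quotient}\label{good}

We prove Proposition \ref{cme}. The first task is to replace $\rho$ by a smooth function.

\begin{lemma}\label{dist}
There is $D\in C^\infty(\Omega)$ with $D\simeq\rho$ such that the function
\[
 \E=\big||\nabla D|^2-1\big|+\rho\sum_{i,j}|X_iX_jD|
\]
is bounded by $C$ and satisfies
\begin{equation}\label{ecarl}
 \int_{\Omega\cap B(\xi_0,2R)}\frac{\E^2}{\rho}\,dx\le CR^{Q-1},\qquad\xi_0\in\p\Omega,\quad R<R_0 .
\end{equation}
\end{lemma}

\begin{proof}
Fix a smooth $\phi\ge0$ with $\phi\ge1$ on $B(0,1)$ and support in some ball $B(0,K)$, depending on the first layer only through its norm. Put
\[
 F_r(x)=r^{-Q}\int_{\G\setminus\Omega}\phi(\delta_{1/r}(x^{-1}y))\,dy .
\]
For $x\in\Omega$ we have $F_r(x)=0$ when $r\le\rho(x)/K$. By (C1), $F_r(x)\ge2t_0$ when $r\ge2\rho(x)$, for a constant $t_0>0$. We may assume $4t_0\le\int\phi$. Let $\Theta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,t_0/2]$ and to $0$ on $[t_0,\infty)$. Define
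\[
 D(x)=c_*\int_0^\infty\Theta(F_r(x))\,dr .
\]
Then $D$ is smooth and $D\simeq\rho$. For a horizontal derivative $X^I$ of order $1$ or $2$,
\begin{equation}\label{der}
 X^ID(x)=c_*\int_{\rho(x)/K}^{2\rho(x)}X^I(\Theta\circ F_r)(x)\,dr .
\end{equation}
Since $|X^IF_r|\le Cr^{-|I|}$, the function $\E$ is bounded.

Apply the same construction to a half-space $H=\{l>0\}$, where $l(x)=\langle x,e\rangle-c$. We get $F^H_r=\Phi(l/r)$, where $\Phi$ is nonincreasing, is independent of $e$, vanishes near $+\infty$ and satisfies $\Phi(0)\ge2t_0$. So we can fix $c_*$ in such a way that $D^H=l$ in $H$, for every $H$.

Let $x\in\Omega$, $\rho=\rho(x)$ and $K'=2K+3$. We claim that
\begin{equation}\label{eb}
 \E(x)\le Cb(\xi,r')\qquad\text{if }\xi\in\p\Omega\cap B(x,2\rho)\text{ and }K'\rho\le r'\le2K'\rho .
\end{equation}
Let $\beta=d_{\xi,r'}(\Omega,H)$. Using the derivatives of the kernel as test functions, we have
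\[
 |X^I(F_r-F_r^H)(x)|\le C\beta\rho^{-|I|},\qquad\rho/K\le r\le2\rho,\quad 0\le|I|\le2 .
\]
As $\E$ is bounded, we may assume that $\beta$ is small. Then $F^H_{\rho/K}(x)<t_0/2$ and $F^H_{2\rho}(x)>t_0$. The first inequality implies $x\in H$, so $F_r^H(x)$ is nondecreasing in $r$. Hence \eqref{der} holds for $D^H$ with the same limits of integration, and $|X^I(D-l)(x)|\le C\beta\rho^{1-|I|}$ for $|I|=1,2$. Since $|\nabla l|=1$ and $X_iX_jl=0$, this proves \eqref{eb}.

We square \eqref{eb}, average it in $(\xi,r')$ with respect to $d\sigma\,dr'/r'$, and integrate in $x$. By (C3) and Fubini's theorem, the integral in \eqref{ecarl} is at most
\[
 C\int_0^{CR}\int_{\Delta(\xi_0,CR)}b(\xi,r')^2\,d\sigma(\xi)\frac{dr'}{r'} .
\]
Theorem \ref{flat} completes the proof.
\end{proof}

The direct bound $|LD|\le C\E/\rho$ is linear in $\E$, whereas \eqref{ecarl} controls its square. The next lemma shows that the linear part is a divergence.

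\begin{lemma}\label{div}
We have $LD=\dv V+g$ in $\Omega$, with $V,g$ smooth, $|V|\le C\E$ and $|g|\le C\E^2/\rho$.
\end{lemma}

\begin{proof}
Write $f\equiv f'$ when $f-f'$ has such a decomposition, and sum over repeated indices. Let $n_i=X_iD$ and $N=|n|^2-1$. We use throughout the bounds $|n|\le C$, $|N|\le\E$ and $D|X_in_j|\le C\E$. First,
\begin{align*}
 LD&\equiv|n|^2X_in_i=(X_jD)\,n_jX_in_i\equiv-D\,X_j(n_jX_in_i)\equiv-Dn_jX_jX_in_i\\
 &=-Dn_jX_iX_jn_i-Dn_j[X_j,X_i]n_i=:J_1+J_2 .
\end{align*}

\step{Estimate of $J_1$.}
Moving $X_i$ and then $X_j$ to the other factor, we find
\[
 J_1\equiv X_i(Dn_j)X_jn_i\equiv n_in_jX_jn_i=\tfrac12n_jX_jN\equiv-\tfrac12N\,X_jn_j\equiv0 .
\]

\step{Estimate of $J_2$.}
Let $c^{ij}_{kl}$ be given by Lemma \ref{matrix} for $Z=[X_j,X_i]$. At each point $x$ we use it with $p=n(x)$. Then
\[
 J_2=-Dn_jc^{ij}_{kl}(n)X_kX_ln_i\equiv X_k\big(Dn_jc^{ij}_{kl}(n)\big)X_ln_i
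 \equiv n_kc^{ij}_{kl}(n)\,n_jX_ln_i .
\]
The last expression vanishes where $|n|\ge1/2$. Elsewhere $\E\ge3/4$, so it is bounded by $C\E/\rho\le C\E^2/\rho$. Thus $J_2\equiv0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cme}]
Let $w=\sum u_i^2$. Then $Lw=2\sum|\nabla u_i|^2$ and $|\nabla w|^2\le2Lw$. Summing the interior $L^2$ estimates for the $u_i$, we also have $\rho|\nabla w|\le C$.

Let $\psi$ be a cutoff function between $B(\xi,R)$ and $B(\xi,2R)$. Let $\kappa:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $0<t<R$ put $\Psi=\psi\,\kappa(D/t)\in C_c^\infty(\Omega)$. By (C3), the part of $B(\xi,2R)$ where $\rho\le Ct$ has measure at most $CtR^{Q-1}$. Hence $\int|\nabla\Psi|\le CR^{Q-1}$.

We integrate by parts and use Lemma \ref{div}. Every term containing $\nabla\Psi$ is bounded by $C\int|\nabla\Psi|$, and so
\begin{align*}
 J:=\int\Psi D\,Lw&\le CR^{Q-1}+\int\Psi w\,LD\\
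 &\le CR^{Q-1}+\int\Psi|V||\nabla w|+\int\Psi|g|
 \le CR^{Q-1}+CR^{(Q-1)/2}J^{1/2}.
\end{align*}
The last inequality follows from \eqref{ecarl} and the Cauchy--Schwarz inequality. Since $J$ is finite, $J\le CR^{Q-1}$. We conclude by letting $t\to0$.
\end{proof}

\begin{remark}
Bounded $C^{1,1}$ domains in groups of step two are chord-arc domains \cite{MM,CG2}. So \eqref{ainf} holds for all such domains in $\He^n$, $n\ge2$, without an outer ball condition. Estimate \eqref{ainf} gives a reverse H\"older inequality for the Poisson kernel with some exponent greater than $1$. In Euclidean Lipschitz domains Dahlberg obtains the exponent $2$. We make no claim about that exponent here.
\end{remark}

\section{Heisenberg case}\label{bad}

We prove Proposition \ref{pert}. Here $L=X^2+Y^2$. The construction uses a corrugation that changes harmonic measure by a relative amount $\eta$, and the intrinsic gradient only by $\eta^2$.

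Let $\varphi\in\mathcal F$ and $T=\p_y+\varphi\p_z$. Let $t=t(y,z)$ solve $Tt=0$ with $t(0,z)=z$. Since $\varphi$ has compact support, $t$ is smooth and $t_z$ lies between two positive constants. Given $\chi\in C_c^\infty(\R^2;[0,1])$, $\eta\in(0,1)$ and a small $r>0$, define
\begin{equation}\label{corr}
 \theta=t/r^2,\qquad\ell=r\,t_z^{-1/2},\qquad\varphi_r=\varphi+\eta\,\ell\chi\sin\theta .
\end{equation}

\begin{lemma}\label{onestep}
There are absolute constants $c_0,\eta_0\in(0,1/2)$ such that, for $\eta\le\eta_0$, the following hold as $r\to0$:
\begin{itemize}
\item[i)] $\varphi_r\to\varphi$ and $\B\varphi_r-\B\varphi-\frac12\eta^2\chi^2\sin2\theta\to0$, uniformly;
\item[ii)] for every smooth $h\ge0$ on $\R^2$,
\[
 \liminf_{r\to0}\int h\chi\sin\theta\,d\mu_{\varphi_r}\ge c_0\eta\int h\chi^2\,d\mu_\varphi .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\psi=\varphi_r-\varphi=O(r)$. Then $\B\varphi_r-\B\varphi=T\psi+\psi\varphi_z+\psi\psi_z$. The first two terms are $O(r)$, because $T\theta=0$. The third is $\eta^2\chi^2\sin\theta\cos\theta+O(r^2)$. This proves i).

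For ii) we test harmonic measure against almost harmonic boundary layers. In Steps 1 and 2, constants may depend on all the data except $r$.

\step{Step 1. The boundary layer.}
Let $f=x-\varphi$, $g=\B\varphi$ and $s=f/\ell$. Then $s\ge-1$ in $\Omega_{\varphi_r}$, and $s=\eta\chi\sin\theta$ on its boundary. In the coordinates $(f,y,z)$,
\[
 X=\p_f,\qquad Y=T+f\p_z-(g+f\varphi_z)\p_f .
\]
Hence, for $k\in\{1,2\}$ and a smooth function $U(y,z,s)$,
\[
 X(Ue^{ik\theta})=\ell^{-1}e^{ik\theta}\p_sU,\qquad
 Y(Ue^{ik\theta})=e^{ik\theta}\big(\ell^{-1}(iks-g\p_s)U+\mathcal RU\big).
\]
Here $\mathcal R$ is a first order operator in $(y,z,s)$ whose coefficients are polynomials in $(s,r)$, smooth in $(y,z)$.

Let $P$ be the solution of $P''=s^2P$ that decays at $+\infty$, with $P(0)=1$. This parabolic cylinder function is positive and convex, so $P'(0)<0$. At $+\infty$ it decays faster than any exponential, together with its derivatives. Direct substitution shows that
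\[
 U_k=\exp\Big(\frac{ikgs^2}{2(1+g^2)}\Big)\,P\Big(s\sqrt{\frac k{1+g^2}}\Big)
\]
solves $\p_s^2U_k+(iks-g\p_s)^2U_k=0$. Given $q\in C_c^\infty(\R^2)$, let $v=qU_ke^{ik\theta}$. The terms of order $r^{-2}$ in $Lv$ cancel, and so
\begin{equation}\label{layer}
 |v|\le Ce^{-s},\qquad|Lv|\le Cr^{-1}e^{-s}\qquad\text{in }\Omega_{\varphi_r}.
\end{equation}

\step{Step 2. The error is negligible.}
Take $\kappa\in C_c^\infty(\R;[0,1])$ with $\kappa=1$ on $[-1,1]$ and $|\kappa'|\le1/2$. The function $\tilde f=x-\kappa(x)\varphi$ satisfies $X\tilde f\ge1/2$ and $|L\tilde f|\le C$. It equals $f$ for $|x|\le1$, and $0<\tilde f\le Cf$ for $x\ge1$. Let $w=\exp(-c'\tilde f/r)$, with $c'>0$ small and fixed. For small $r$ we have
\[
 e^{-s}\le Cw,\qquad w\le C,\qquad Lw\ge c\,r^{-2}w\qquad\text{in }\Omega_{\varphi_r}.
\]
By Dynkin's formula, the expected integral of $w$ along the diffusion, up to its exit from $\Omega_{\varphi_r}$, is at most $Cr^2$. Applying the formula to $v$ and using \eqref{layer}, we get $\int v\,d\omega^o=v(o)+O(r)$. Since $v(o)\to0$,
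\begin{equation}\label{test}
 \lim_{r\to0}\int q\,e^{ik\theta}\,U_k(y,z,\eta\chi\sin\theta)\,d\mu_{\varphi_r}=0 .
\end{equation}

\step{Step 3. Expansion in $\eta$.}
Constants are now absolute, because $|g|\le1$. Let $\gamma=|P'(0)|(1+g^2)^{-1/2}$. For $|s|\le1$ we have $U_1=1-\gamma s+O(s^2)$ and $U_2=1+O(s)$.

Take the imaginary part of \eqref{test} with $k=1$ and $q=h\chi$. Take also its real part with $k=2$ and $q=h\chi^2\gamma$. With $m_r=\int h\chi^2d\mu_{\varphi_r}$, we obtain
\begin{gather*}
 \int h\chi\sin\theta\,d\mu_{\varphi_r}\ge\eta\int h\chi^2\gamma\sin^2\theta\,d\mu_{\varphi_r}-C\eta^2m_r-o(1),\\
 \Big|\int h\chi^2\gamma\cos2\theta\,d\mu_{\varphi_r}\Big|\le C\eta\,m_r+o(1).
\end{gather*}
Now $2\sin^2\theta=1-\cos2\theta$ and $\gamma\ge|P'(0)|/\sqrt2$. Moreover $m_r\to\int h\chi^2d\mu_\varphi$ by \eqref{weak}. This gives ii) for $\eta_0$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pert}]
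We may assume $\|\varphi\|_\infty+\e<1$ and $\|\B\varphi\|_\infty+\e<1$. Fix $\chi\in C_c^\infty(\R^2;[0,1])$ with $\chi=1$ on $K$, and let $K'$ be its support. Fix $\Theta\in C_c^\infty((-\e/2,\e/2);[0,1])$ with $\Theta=1$ on $[-\e/4,\e/4]$. For $\eta\le\eta_0$ with $\eta^2\le\e/4$, put
\[
 N=\lceil\eta^{-3}\rceil,\qquad\lambda=c_0\eta/3 .
\]

\step{Step 1. The construction.}
We start with $\varphi_0=\varphi$ and $G_0=S_0=A_0=0$. For $j=1,\dots,N$, we obtain $\varphi_j$ from $\varphi_{j-1}$ by \eqref{corr}, with the cutoff $\chi_j=\chi\,\Theta(G_{j-1})$ and a scale $r_j$ to be chosen. With $\theta_j$ the corresponding phase, we let
\begin{gather*}
 G_j=G_{j-1}+\tfrac12\eta^2\chi_j^2\sin2\theta_j,\qquad S_j=S_{j-1}+\chi_j\sin\theta_j,\\
 A_j=A_{j-1}+\chi_j^2,\qquad M_j=\exp(-\lambda S_j+\lambda^2A_j).
\end{gather*}
Since $\chi_j=0$ where $|G_{j-1}|\ge\e/2$, we always have $|G_j|\le3\e/4$. We claim that the $r_j$ can be chosen successively so that
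\begin{gather}
 \|\varphi_j-\varphi\|_\infty+\|\B\varphi_j-\B\varphi-G_j\|_\infty\le\frac{j\e}{8N},\label{i1}\\
 \int S_j^2\,dy\,dz\le2j|K'|,\qquad\int G_j^2\,dy\,dz\le j\eta^4|K'|,\label{i2}\\
 \int M_j\,d\mu_{\varphi_j}\le1+\frac jN.\label{i3}
\end{gather}
Estimate \eqref{i1} follows from Lemma \ref{onestep} i), and it keeps $\varphi_j$ in $\mathcal F$. In \eqref{i2} we expand the squares. The mixed terms tend to $0$ as $r_j\to0$, by the Riemann--Lebesgue lemma in the coordinates $(y,t)$.

For \eqref{i3}, the inequality $e^u\le1+u+u^2$, valid for $|u|\le1$, gives
\[
 M_j\le M_{j-1}\big(1-\lambda\chi_j\sin\theta_j+3\lambda^2\chi_j^2\big).
\]
By \eqref{weak} and Lemma \ref{onestep} ii) with $h=M_{j-1}$,
\[
 \limsup_{r_j\to0}\int M_j\,d\mu_{\varphi_j}
 \le\int M_{j-1}\big(1+\lambda(3\lambda-c_0\eta)\chi_j^2\big)\,d\mu_{\varphi_{j-1}}
 =\int M_{j-1}\,d\mu_{\varphi_{j-1}} .
\]
The claim follows.

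\step{Step 2. Separation of the measures.}
Let $\varphi'=\varphi_N$ and
\[
 F=K\cap\{A_N\ge N/2\}\cap\{|S_N|\le\lambda N/4\}.
\]
The two uniform estimates in the statement follow from \eqref{i1}. On $F$ we have $M_N\ge\exp(\lambda^2N/4)$, so \eqref{i3} gives
\[
 \mu_{\varphi'}(F)\le2\exp(-\lambda^2N/4).
\]
On $K$ we have $\chi_j=1$ unless $|G_{j-1}|>\e/4$. By \eqref{i2} and Chebyshev's inequality,
\[
 \int_K(N-A_N)\,dy\,dz\le16\,\e^{-2}N^2\eta^4|K'| .
\]
Together with the bound for $S_N$, this yields
\[
 |K\setminus F|\le32|K'|\Big(\frac{N\eta^4}{\e^2}+\frac1{\lambda^2N}\Big).
\]
As $\eta\to0$ we have $N\eta^4\to0$ and $\lambda^2N\to\infty$. So both $\mu_{\varphi'}(F)$ and $|K\setminus F|$ are less than $\e$ for $\eta$ small.
\end{proof}

\end{document}
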